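\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\prf}{\noindent{\bf Proof:} }
\newcommand{\eprf}{\hfill\vrule height7pt width4pt depth1pt\medskip}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\{0,1\}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Pred}{\mathrm{Pred}}
\newcommand{\AC}{\mathrm{AC}^0}

\title{Polynomials of polylogarithmic degree\\ are agnostically learnable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a fixed prime, and let $f$ be a Boolean function on $n$ bits whose
distance from the polynomials of degree $d$ over $\F_p$ is $\opt$. The Gowers
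norm certifies nothing about such a distance, say $\opt=1/4$, once $d$ exceeds
$\log n$. In this paper we give a test and a learning algorithm that work far
beyond this degree. Given query access to $f$, the algorithm finds a circuit at
distance at most $(1+\gamma)\opt+\epsilon$ from $f$, in time
$\exp(O(d\log n/\gamma)^2)\cdot\epsilon^{-O(1/\gamma)}$. There is no restriction
on $\opt$, and the errors may be adversarial.

It follows that $\AC[p]$ can be agnostically learned, with membership queries and
in quasipolynomial time, to error $(1+\gamma)\opt+\epsilon$. The guarantee of
Carmosino, Impagliazzo, Kabanets and Kolokolova was
$\mathrm{polylog}(n)\cdot\opt+\epsilon$.

We replace the Gowers norm by the rank of a moment matrix, and prove an inverse
theorem for this rank, with circuits as the approximants and essentially no loss
in the distance.
\end{abstract}

\section{Introduction}

Suppose a function can be non-trivially approximated by a low-degree polynomial
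over a finite field. We ask whether this can be detected from a few values of the
function, and whether an equally good approximation can then be found.

Fix a prime $p$ and let $\F=\F_p$. We regard $\B$ as a subset of $\F$. Implied
constants may depend on $p$, but not on the number of variables $n\ge2$ or on the
degree $d\ge1$. For functions $f,h$ on $\B^n$, let
$\dist(f,h)=\Pr_x\{f(x)\ne h(x)\}$, where $x$ is uniform.

\begin{definition}
For $f:\B^n\to\B$, let $\opt_d(f)$ be the minimum of $\dist(f,P)$ over all
polynomials $P\in\F[x_1,\dots,x_n]$ of degree at most $d$.
\end{definition}

Always $\opt_d(f)\le1/2$. For $p=2$ this is the distance of $f$ from the
Reed--Muller code of order $d$, and $1-2\,\opt_d(f)$ is the largest correlation of
$f$ with a polynomial of degree $d$.

The usual tool for this question is the Gowers norm. Over $\F_2$, correlation
$\epsilon$ with a polynomial of degree $d$ implies that a random derivative of
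order $d+1$ has bias at least $\epsilon^{2^{d+1}}$. This test has two defects.
First, its converse is false, as was shown by Lovett, Meshulam and Samorodnitsky
\cite{lms} and by Green and Tao \cite{gt}. The converse is restored by allowing a
wider class of approximants, the non-classical polynomials \cite{btz,tz}.
Second, the guaranteed bias is doubly exponentially small in $d$. For
$\epsilon=1/2$ and $d\ge\log_2n$ it is below $2^{-n}$, which is less than the bias
of a random function. No inverse theorem can repair this. The degrees relevant to
constant-depth circuits are polylogarithmic in $n$, and so are out of reach.

We prove two claims that hold at such degrees. The first is our main result.

\begin{theorem}\label{thm:learn}
There is a randomized algorithm which, given $n$, $d$, parameters
$0<\gamma,\epsilon\le1/2$, and query access to any $f:\B^n\to\B$, outputs with
probability at least $2/3$ a circuit $h$ such that
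\[
\dist(f,h)\le(1+\gamma)\,\opt_d(f)+\epsilon .
\]
The queries are non-adaptive, and the running time is
\[
\exp\left(O\left(\frac{d^2\log^2n}{\gamma^2}\right)\right)\cdot\epsilon^{-O(1/\gamma)} .
\]
\end{theorem}

Two special cases show the range of the theorem.
\begin{itemize}
\item Large distances. Since $\opt_d(f)\le1/2$, the choice $\gamma=\epsilon$ gives
error $\opt_d(f)+2\epsilon$ in time $\exp(O(d\log n/\epsilon)^2)$. This is
quasipolynomial when $d$ and $1/\epsilon$ are polylogarithmic in $n$. For fixed
$\epsilon$ it is $2^{o(n)}$ whenever $d=o(\sqrt n/\log n)$.
\item Small distances. For fixed $\gamma$ the time is polynomial in $1/\epsilon$.
So the error is within a factor arbitrarily close to $1$ of $\opt_d(f)$, even when
$\opt_d(f)$ is quasipolynomially small.
\end{itemize}
Every function of $d$ variables is a polynomial of degree $d$, so $2^{\Omega(d)}$
queries are necessary. The dependence of the exponent on $d$ is therefore optimal
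up to a square.

The second claim is a substitute for the Gowers norm, together with its inverse
theorem.

\begin{theorem}\label{thm:inverse}
For all $n,d$ and $0<\gamma\le1/2$ there are $M=\exp(O(d\log n/\gamma)^2)$ and a
randomized test with the following properties. The test makes $M$ non-adaptive
queries to $f:\B^n\to\B$, runs in time $M^{O(1)}$, and returns a number in $[0,1]$.
Its expected value $\rho(f)$ satisfies:
\begin{itemize}
\item $\rho(f)\le\opt_d(f)$;
\item there is a circuit $h$ of size $M^{O(1)}$ with $\dist(f,h)\le\rho(f)+\gamma$.
\end{itemize}
\end{theorem}

These results fall short of the ideal in two ways. The circuit $h$ compares the
ranks of two matrices whose entries are sums of functions of few variables. It need
not be a polynomial of low degree, so we obtain neither a decoder that returns a
codeword nor an inverse theorem with polynomials as the approximants. Also, the
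running time is exponential in $1/\gamma^2$. We do not know how to reach error
$\opt_d(f)+1/n$ in quasipolynomial time.

\subsection{Related work}

Algorithms that return an actual polynomial at every distance below $1/2$ were
given for $d=1$ by Goldreich and Levin \cite{gl}, for $d=2$ by Tulsiani and Wolf
\cite{tw}, and for $d=3$ by Kim, Li and Tidor \cite{klt}. In the quadratic case,
Bri\"et and Castro-Silva \cite{bc} obtain nearly optimal correlation, and
Arunachalam, Dutt, Grewal and Gupte \cite{adgg} obtain time polynomial in $n$ and
$1/\epsilon$. The recent quantitative inverse theorems of Mili\'cevi\'c \cite{mil}
and of Green and Peluse \cite{gp} also concern a fixed degree. On the side of lower
bounds, Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{chlltv} recently
proved exponentially small correlation bounds, for an explicit function, beyond
logarithmic degree.

The closest work is that of Carmosino, Impagliazzo, Kabanets and Kolokolova. In
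\cite{cikk16} they learn $\AC[p]$ by using the Razborov--Smolensky lower bound
\cite{raz,smo}, viewed as a natural property \cite{rr}, to break the
Nisan--Wigderson generator \cite{nw}. In \cite{cikk17} they extend this to
arbitrary target functions, with error $\mathrm{polylog}(n)\cdot\opt+\epsilon$.
This is the best guarantee we know of in quasipolynomial time. It says nothing when
$\opt$ is a constant.

We follow their plan, and the generator of Section~\ref{sec:design} is the
Reed--Solomon design of \cite{nw}. Our other ingredients also have a history. The
rank we use is a form of Smolensky's dimension argument, and the matrix underlies
the decoder of Saptharishi, Shpilka and Volk \cite{ssv} for random errors.
Proposition~\ref{pro:indep} is the argument of Kudekar et al.\ \cite{kkmpsu} that
Reed--Muller codes achieve capacity on the erasure channel. Predicting a bit from
the discrete derivative of a Lipschitz function goes back to Cover \cite{cover}.

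The new step is in how these are combined. A distinguisher with a yes/no answer
loses, in the hybrid argument, a factor equal to the output length of the
generator. This forces one to amplify the hardness of $f$ first, which also
amplifies its errors. We use the numerical value of the rank instead. It changes by
at most one when one value of $f$ changes, and the hybrid argument then loses
nothing. Stopping the hybrid slightly short of the uniform distribution turns the
remaining additive error into a multiplicative one.

\subsection{The case of constant-depth circuits}

Let $\mathcal C$ be the class of circuits of size $s\ge n$ and depth $k$ with AND,
OR, NOT and $\mathrm{MOD}_p$ gates of unbounded fan-in. Let
$\opt_{\mathcal C}(f)$ be the distance of $f$ from $\mathcal C$.

\begin{corollary}\label{cor:circuits}
Given query access to any $f:\B^n\to\B$, one can find, with probability at least
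$2/3$, a circuit $h$ with $\dist(f,h)\le(1+\gamma)\,\opt_{\mathcal C}(f)+\epsilon$,
in time $\exp\left(O(\log(s/\epsilon))^{2k+2}/\gamma^2\right)$.
\end{corollary}

\prf By \cite{raz,smo}, every member of $\mathcal C$ is within distance
$\epsilon/4$ of a polynomial of degree $d=O(\log(s/\epsilon))^k$. Hence
$\opt_d(f)\le\opt_{\mathcal C}(f)+\epsilon/4$. Apply Theorem~\ref{thm:learn} with
$\epsilon/2$ in place of $\epsilon$. \eprf

The rest of the paper is organized as follows. Section~\ref{sec:notions} defines
the rank and the predictor, and proves the claims we need about them.
Section~\ref{sec:learn} contains the proof of Theorem~\ref{thm:learn}, and
Section~\ref{sec:inverse} that of Theorem~\ref{thm:inverse}.

\section{Some useful notions and claims}\label{sec:notions}

Throughout, $0<\gamma\le1/2$ and $0<\eta\le\gamma/20$. We set
\[
t=\lceil\log_pn\rceil,\qquad D=(p-1)^2\,t\,d,\qquad \beta=\frac1{2+\gamma}.
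\]
For a sufficiently large constant $C_0$, let $\ell$ be the least multiple of $t$
such that
\begin{equation}\label{eq:ell}
\ell\ge C_0\left(\frac{D^2}{\gamma^2}+\frac{\log(1/\eta)}{\gamma}\right).
\end{equation}
Let $Y=\F^\ell$ and $M=|Y|=p^\ell$. Note that $M\ge n$.

\subsection{Moment matrices and their rank}

Let $L=(p-1)\ell$ and $j=\lfloor(L-D-1)/2\rfloor$. For $y\in Y$, let $v_y$ be the
column vector of the values at $y$ of all monomials which have total degree at most
$j$ and degree less than $p$ in each variable. For $g:Y\to\F$ define
\[
B_g=\sum_{y\in Y}g(y)\,v_yv_y^{T},\qquad \Phi(g)=\rank\,B_g .
\]
For $Z\subseteq Y$, let $\nu(Z)=|Z|-\dim\mathrm{Span}\{v_y:y\in Z\}$.

\begin{lemma}\label{lem:rank}
Let $g,g',P$ be functions from $Y$ to $\F$.
\begin{enumerate}
\item If $\deg P\le D$, then $\Phi(g+P)=\Phi(g)$. In particular, $\Phi(P)=0$.
\item $|\Phi(g)-\Phi(g')|\le|\{y:g(y)\ne g'(y)\}|$.
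\item If $Z$ is the support of $g$, then $\Phi(g)\ge|Z|-2\nu(Z)$.
\end{enumerate}
\end{lemma}

\prf The map $g\mapsto B_g$ is linear. Each entry of $B_P$ is the sum over $Y$ of a
polynomial of degree at most $D+2j<L$, and every such sum vanishes. This gives the
first claim. The second holds because each $v_yv_y^T$ has rank one.

For the third, write $B_g=A^T\Lambda A$, where $A$ has rows $v_y^T$, $y\in Z$, and
$\Lambda$ is an invertible diagonal matrix of order $|Z|$. Sylvester's inequality
gives $\rank\,B_g\ge2\,\rank\,A-|Z|=|Z|-2\nu(Z)$. \eprf

\subsection{The rank of a noisy polynomial}

The monomials in $v_y$ are linearly independent as functions on $Y$. So the vectors
$v_y$ span a space of dimension $RM$, where $R$ is the probability that a sum of
$\ell$ independent uniform elements of $\{0,\dots,p-1\}$ is at most $j$. This sum is
symmetric about $L/2$, and it takes any one value with probability
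$O(1/\sqrt\ell)$. Since $j\ge L/2-D/2-1$, it follows from (\ref{eq:ell}) that
\begin{equation}\label{eq:rate}
R\ge\frac12-O\left(\frac D{\sqrt\ell}\right)\ge\frac12-\frac\gamma{20}.
\end{equation}

We will use a theorem of Friedgut and Kalai \cite{fk}. Here $\mu_a$ is the product
measure in which each coordinate is $1$ with probability $a$.

\begin{theorem}\label{thm:fk}
There is an absolute constant $c$ such that the following holds. Let
$\mathcal A\subseteq\B^m$ be increasing and invariant under a transitive group of
permutations of the coordinates, and let $0<\eta<1/2$. If
$\mu_a(\mathcal A)>\eta$, then $\mu_{a'}(\mathcal A)>1-\eta$ whenever
$a+c\log(1/2\eta)/\log m\le a'\le1$.
\end{theorem}

\begin{proposition}\label{pro:indep}
Let $Z$ contain each point of $Y$ independently with probability $\beta$. Then
$\E\,\nu(Z)\le\eta M$.
\end{proposition}

\prf Let $\theta(a)$ be the probability that $v_y$ lies in the span of the vectors
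indexed by a random subset of $Y\setminus\{y\}$ of density $a$. An invertible affine
map of $Y$ preserves the space of polynomials of degree at most $j$, and hence
preserves the linear relations among the vectors $v_y$. So $\theta$ does not depend
on $y$. For $y=0$ the event in question is increasing and is invariant under
$GL_\ell(\F)$, which is transitive on $Y\setminus\{0\}$.

Give the points of $Y$ independent uniform labels in $[0,1]$. Go through them in
increasing order, and keep $v_y$ if it is not in the span of the earlier vectors.
Exactly $RM$ vectors are kept. A point with label $a$ is kept with probability
$1-\theta(a)$. Therefore
\[
R=\int_0^1(1-\theta(a))\,da .
\]
Let $w=c\log(1/2\eta)/\log(M-1)$. By (\ref{eq:ell}), $w\le\gamma/20$. If
$\theta(\beta)>\eta$, then Theorem~\ref{thm:fk} gives $\theta(a)>1-\eta$ for
$a\ge\beta+w$, and so
\[
R\le\beta+w+\eta\le\left(\frac12-\frac\gamma5\right)+\frac\gamma{10}.
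\]
This contradicts (\ref{eq:rate}). Hence $\theta(\beta)\le\eta$.

Finally, $\nu(Z)$ is at most the number of $y\in Z$ for which $v_y$ is in the span
of the other vectors indexed by $Z$. The expectation of this number is
$\beta M\theta(\beta)\le\eta M$. \eprf

For $g:Y\to\B$ and $0\le\tau\le1$, let $g_\tau:Y\to\B$ be the random function
obtained by flipping each value of $g$ independently with probability $\tau$.

\begin{corollary}\label{cor:noisy}
If $P:Y\to\B$ has degree at most $D$, then $\E\,\Phi(P_\beta)\ge(\beta-2\eta)M$.
\end{corollary}

\prf The support of $P_\beta-P$ is the set $Z$ of flipped points. By
Lemma~\ref{lem:rank}, $\Phi(P_\beta)=\Phi(P_\beta-P)\ge|Z|-2\nu(Z)$. Take
expectations and use Proposition~\ref{pro:indep}. \eprf

\subsection{Predicting a value from the rank}

For $g:Y\to\B$, let $g^{y\to a}$ be $g$ with its value at $y$ set to $a$. For a bit
$\sigma$, define $\Pred(g,y,\sigma)$ to be the $a\in\B$ for which
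$\Phi(g^{y\to a})$ is smaller, and to be $\sigma$ if the two ranks are equal. Note
that $\Pred(g,y,\sigma)$ does not depend on $g(y)$.

We first add noise to $g$, at a random rate, and then predict. For $0<b\le1/2$ let
\[
\mathrm{err}_b(g)=\Pr\{\Pred(g_\tau,y,\sigma)\ne g(y)\},
\]
where $\tau\in[0,b]$, $y\in Y$ and $\sigma\in\B$ are uniform and independent, and
the probability is also over the noise. The next identity takes the place of the
hybrid argument.

\begin{proposition}\label{pro:predict}
For every $g:Y\to\B$,
\[
\mathrm{err}_b(g)=\frac12-\frac{\E\,\Phi(g_b)-\Phi(g)}{2bM}.
\]
\end{proposition}

\prf Let
\[
\Delta_y(\tau)=\Phi\left(g_\tau^{\,y\to1-g(y)}\right)-\Phi\left(g_\tau^{\,y\to g(y)}\right).
\]
By Lemma~\ref{lem:rank}, $\Delta_y(\tau)\in\{1,0,-1\}$. In these three cases the
prediction is wrong with probability $0$, $1/2$ and $1$ respectively, over the
choice of $\sigma$. So for fixed $y$ and $\tau$ it is wrong with probability
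$(1-\E\,\Delta_y(\tau))/2$.

Now let $\varphi(\tau)=\E\,\Phi(g_\tau)$. If each point $y$ is given its own
flipping probability $\tau_y$, the expected rank is multilinear in the $\tau_y$.
When all of them equal $\tau$, its partial derivative in $\tau_y$ is
$\E\,\Delta_y(\tau)$. Hence $\varphi'(\tau)=\sum_y\E\,\Delta_y(\tau)$, and
\[
\mathrm{err}_b(g)=\frac1b\int_0^b\left(\frac12-\frac{\varphi'(\tau)}{2M}\right)d\tau
=\frac12-\frac{\varphi(b)-\varphi(0)}{2bM}.
\]
\eprf

\subsection{From prediction to a circuit}\label{sec:design}

Let $K$ be the field with $p^t$ elements, and fix distinct
$\alpha_1,\dots,\alpha_n\in K$. Let $r=\ell/t$. We identify $Y$, as a vector space
over $\F$, with the space of univariate polynomials over $K$ of degree less than $r$.

A {\it seed} is a tuple $z=(z_1,\dots,z_n)$ of functions $z_i:K\to\B$. It defines a
map from $Y$ to $\B^n$,
\[
X_z(y)=\big(z_1(y(\alpha_1)),\dots,z_n(y(\alpha_n))\big).
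\]
We write $f^z=f\circ X_z$. This is a Boolean function on $Y$.

\begin{lemma}\label{lem:design}
For every $f:\B^n\to\B$ and every seed $z$ there is $P^z:Y\to\B$ of degree at most
$D$ such that, for a uniformly random seed,
\[
\E_z\,|\{y:f^z(y)\ne P^z(y)\}|\le M\cdot\opt_d(f).
\]
\end{lemma}

\prf Let $Q$ be a polynomial of degree at most $d$ closest to $f$, and let
$P=Q^{p-1}$. Then $P$ takes values in $\B$, has degree at most $(p-1)d$, and agrees
with $f$ wherever $Q$ does. Set $P^z=P\circ X_z$.

The map $y\mapsto y(\alpha_i)$ is $\F$-linear, and every function from $K\cong\F^t$
to $\F$ has degree at most $(p-1)t$. So each coordinate of $X_z$ has degree at most
$(p-1)t$, and $\deg P^z\le D$. For each fixed $y$ the point $X_z(y)$ is uniform in
$\B^n$, which gives the inequality. \eprf

\begin{proposition}\label{pro:circuit}
Let $0<b\le1/2$. There is a randomized procedure which makes at most $M^2$
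non-adaptive queries to $f$, runs in time $M^{O(1)}$, and outputs a circuit $h$ with
\[
\E\,\dist(f,h)\le\E_z\,\mathrm{err}_b(f^z)+\eta .
\]
\end{proposition}

\prf Choose uniformly and independently a seed $z$, a point $y_0\in Y$, a bit
$\sigma$, and a rate $\tau\in[0,b]$. Choose a set $N\subseteq Y$ containing each
point independently with probability $\tau$.

For $x\in\B^n$, let $z[x]$ be the seed obtained from $z$ by replacing the value
$z_i(y_0(\alpha_i))$ with $x_i$, for every $i$. Then $X_{z[x]}(y_0)=x$.

If $y\ne y_0$, then $y(\alpha_i)=y_0(\alpha_i)$ for at most $r-1$ indices $i$. The
point $X_{z[x]}(y)$ depends on $x$ only through these coordinates, so it takes at
most $2^{r-1}\le M$ values. Query $f$ at all of them, for all $y\ne y_0$, and store
the answers.

The circuit $h$ works as follows. On input $x$ it looks up the values of
$f^{z[x]}$ on $Y\setminus\{y_0\}$. It flips those indexed by $N$, obtaining a word
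$g$, and outputs $\Pred(g,y_0,\sigma)$. This takes two rank computations on matrices
of order at most $M$, so $h$ has size $M^{O(1)}$.

If $x$ is uniform, then the seed $z[x]$ is uniform and is independent of
$(y_0,\sigma,\tau,N)$. Moreover, $f(x)=f^{z[x]}(y_0)$. So the probability that
$h(x)\ne f(x)$, over $x$ and all the random choices, is exactly
$\E_z\,\mathrm{err}_b(f^z)$.

To use only finitely many random bits, we round $\tau$ to within $\eta/M$. This
changes the distribution of $N$ by at most $\eta$ in statistical distance. \eprf

\section{Proof of Theorem~\ref{thm:learn}}\label{sec:learn}

It suffices to achieve error $(1+O(\gamma))\opt_d(f)+O(\epsilon)$, since the two
parameters can then be rescaled. Take $\eta=\min\{\epsilon,\gamma\}/20$. By
(\ref{eq:ell}), and since $\log(1/\gamma)\le1/\gamma$,
\[
M=\exp\left(O\left(\frac{d^2\log^2n}{\gamma^2}\right)\right)\cdot\epsilon^{-O(1/\gamma)} .
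\]

\subsection{The error of the predictor}

The rank of $g$ is at most its distance from a polynomial. After noise of rate
$\beta$, the rank is almost as large as that of a noisy polynomial. Comparing the
two gives the main estimate.

\begin{lemma}\label{lem:main}
Let $g,P:Y\to\B$ differ at $e$ points, and let $\deg P\le D$. Then
\[
\mathrm{err}_\beta(g)\le(1+\gamma)\frac eM+3\eta .
\]
\end{lemma}

\prf By Lemma~\ref{lem:rank}, $\Phi(g)\le e$.

We couple $g_\beta$ and $P_\beta$ point by point. Where $g=P$ we use the same flips.
At each of the other $e$ points, $g_\beta$ agrees with $P$ with probability $\beta$,
while $P_\beta$ agrees with $P$ with probability $1-\beta$. So there the two values
can be coupled to differ with probability $1-2\beta$. By Lemma~\ref{lem:rank} and
Corollary~\ref{cor:noisy},
\[
\E\,\Phi(g_\beta)\ge\E\,\Phi(P_\beta)-(1-2\beta)e\ge(\beta-2\eta)M-(1-2\beta)e .
\]
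Proposition~\ref{pro:predict} now gives
\[
\mathrm{err}_\beta(g)\le\frac12-\frac{(\beta-2\eta)M-(2-2\beta)e}{2\beta M}
=\frac{1-\beta}{\beta}\cdot\frac eM+\frac\eta\beta .
\]
Finally, $(1-\beta)/\beta=1+\gamma$ and $1/\beta\le3$. \eprf

Apply the lemma to $g=f^z$ and to the polynomial $P^z$ of Lemma~\ref{lem:design},
and average over $z$. It follows that the procedure of
Proposition~\ref{pro:circuit}, with $b=\beta$, outputs a circuit satisfying
\begin{equation}\label{eq:mean}
\E\,\dist(f,h)\le a,\qquad\mbox{where}\quad a=(1+\gamma)\,\opt_d(f)+4\eta .
\end{equation}

\subsection{Choosing a good circuit}

By (\ref{eq:mean}) and Markov's inequality, one run of the procedure gives
$\dist(f,h)\le(1+\gamma)a$ with probability at least $\gamma/(1+\gamma)\ge\gamma/2$.
Make $k=\lceil6/\gamma\rceil$ independent runs, obtaining $h_1,\dots,h_k$. With
probability at least $1-e^{-3}$, one of these circuits satisfies the bound.

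Let $\delta_i=\dist(f,h_i)$. Query $f$ at $O(\log k/(\gamma\eta))$ new uniform points,
and let $\hat\delta_i$ be the fraction of them at which $h_i$ differs from $f$. By
Bernstein's inequality, with probability at least $9/10$,
\[
|\hat\delta_i-\delta_i|\le\gamma\delta_i+\eta\qquad\mbox{for all }i .
\]
Output the circuit with the smallest $\hat\delta_i$. When both events hold, which
happens with probability more than $2/3$, its distance from $f$ is at most
\[
\frac{(1+\gamma)^2a+2\eta}{1-\gamma}\le(1+O(\gamma))\,\opt_d(f)+O(\epsilon).
\]
No query depends on the answer to another. Since $M\ge n$ and $M\ge1/\eta\ge1/\gamma$,
the total time is $M^{O(1)}$. This completes the proof of Theorem~\ref{thm:learn}.
\eprf

\section{Proof of Theorem~\ref{thm:inverse}}\label{sec:inverse}

Take $\eta=\gamma/20$, so that $M=\exp(O(d\log n/\gamma)^2)$. The test chooses a
uniform seed $z$, reads the $M$ values of $f^z$, and returns $\Phi(f^z)/M$. Thus
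\[
\rho(f)=\E_z\,\Phi(f^z)/M .
\]
The inequality $\rho(f)\le\opt_d(f)$ is immediate from Lemmas~\ref{lem:rank}
and~\ref{lem:design}.

For the inverse statement we let the noise run all the way to $b=1/2$. For every
$g$, the function $g_{1/2}$ is uniformly random. It can be coupled with the noisy
zero function $0_\beta$ so that the two differ at each point with probability
$1/2-\beta$. By Lemma~\ref{lem:rank} and Corollary~\ref{cor:noisy},
\[
\E\,\Phi(g_{1/2})\ge(\beta-2\eta)M-(1/2-\beta)M .
\]
Substituting in Proposition~\ref{pro:predict},
\[
\mathrm{err}_{1/2}(g)\le\frac{\Phi(g)}M+(1-2\beta)+2\eta
\le\frac{\Phi(g)}M+\frac\gamma2+2\eta .
\]
Take $g=f^z$ and average over $z$. The procedure of Proposition~\ref{pro:circuit},
with $b=1/2$, outputs a circuit of size $M^{O(1)}$ whose expected distance from $f$
is at most $\rho(f)+\gamma/2+3\eta<\rho(f)+\gamma$. Some outcome of the procedure is
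at least this good, and Theorem~\ref{thm:inverse} follows. \eprf

\end{document}
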